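\documentclass[leqno,a4paper,11pt]{article}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{cla}{Claim}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{conv}[thm]{Convention}
\numberwithin{equation}{section}
\newcommand{\dep}{\operatorname{dep}}
\newcommand{\M}{\mathcal M}

\title{\normalsize\bfseries GROWTH OF THOMPSON'S GROUPS $T$ AND $V$\\ AND OF THEIR SUBGROUPS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that Thompson's groups $T$ and $V$ have purely exponential growth and a growth gap for every finite generating set. That is, balls have size $e^{\omega n}$ up to a bounded factor, and the relative growth rates of all proper subgroups are bounded away from $\omega$. These groups are simple and have no Morse elements, so the counting methods of negative curvature do not apply to them. We show instead that all but an exponentially small proportion of a ball contracts any given pair of points of the Cantor set. It also follows that north--south dynamics and free subgroups are exponentially generic, and that the conjugacy growth is comparable to $e^{\omega n}/n$.
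\end{abstract}

\tableofcontents

\section{Introduction}

Let $G$ be an infinite group with a finite symmetric generating set $S$. Write $|g|$ for the word length, and $B(n)$ and $S(n)$ for the ball and the sphere of radius $n$. The \emph{relative exponential growth rate} of a subset $A\subset G$ is
$$\omega(A)=\limsup_{n\to\infty}\frac1n\log\#(A\cap B(n)).$$
For a subgroup $H$, the number $\omega(G/H)$ is defined in the same way, by counting the cosets that meet $B(n)$. X.~Legaspi \cite{Leg} studies when
\begin{equation}\label{eq:system}
\begin{cases}\omega(H)<\omega(G),\\ \omega(G/H)=\omega(G),\end{cases}
\end{equation}
and discusses whether the inequality is uniform in $H$. We say that $(G,S)$ has a \emph{growth gap} if
$$\sup\{\omega(H): [G:H]=\infty\}<\omega(G).$$
A closely related problem is whether $(G,S)$ has \emph{purely exponential growth}, which means that $\#B(n)\,e^{-\omega(G)n}$ is bounded.

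The known answers come mostly from negative curvature. Non-elementary hyperbolic groups have purely exponential growth \cite{Coo}, and their infinite index quasi-convex subgroups satisfy \eqref{eq:system} \cite{DFW,Ant}. W.~Yang \cite{Yang} and Legaspi \cite{Leg} obtained results of this kind from a single strongly contracting or constricting element. L.~Ding and Yang \cite{DY} proved exponential genericity of WPD elements and growth tightness for every word metric on an acylindrically hyperbolic group.

Growth gaps are rarer. They fail for free groups \cite{DFW} and for compact special groups \cite{LW}. They hold for hyperbolic groups with Property (T) \cite{CDS}, and for one well-chosen generating set of a lattice with Property (T) \cite{SY}. In general, having a growth gap depends on the generating set \cite{SY}.

We settle both problems, for all generating sets, for two groups that have neither a constricting element nor Property (T). We state these applications first and then the general theorems behind them.

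\paragraph{Thompson's groups.}
Let $X=\{0,1\}^{\mathbb N}$. Thompson's group $V$ consists of the homeomorphisms of $X$ that locally replace one finite prefix by another. Its subgroups $F$ and $T$ consist of the elements that preserve the lexicographic order and the associated cyclic order, respectively. The groups $T$ and $V$ are infinite, finitely presented and simple \cite{CFP}, and they have the Haagerup property \cite{Far}. They have linear divergence \cite{GS}, so their Cayley graphs admit no Morse element and no constricting element.

An open set $U\neq\varnothing$ is \emph{wandering} for a subgroup $H$ if every non-trivial element of $H$ moves $U$ off itself.

\begin{thm}\label{th:thompson}
Let $G$ be $T$ or $V$, and let $S$ be any finite symmetric generating set. There are $C\ge1$ and $\varepsilon>0$ such that:
\begin{enumerate}[label=(\roman*)]
\item $e^{\omega(G)n}\le\#B(n)\le Ce^{\omega(G)n}$ for every $n\ge0$.
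\item $\omega(H)\le\omega(G)-\varepsilon$ for every proper subgroup $H$ of $G$.
\item $\omega(G/H)=\omega(G)$ for every subgroup $H$ with a wandering open set.
\end{enumerate}
\end{thm}

In (ii), the subgroup need not be quasi-convex in any sense, or even finitely generated. For instance, $F$ grows exponentially more slowly than $T$ in every word metric of $T$.

\paragraph{Generic elements.}
An element $g\in V$ is \emph{north--south} if there are distinct points $g^+,g^-\in X$ such that $g^k$ converges to the constant map $g^+$, uniformly on compact subsets of $X-\{g^-\}$, as $k\to+\infty$. S.~Cleary and A.~Fossas Tenas \cite{CF} showed that north--south elements and free subgroups have positive density in $T$ and $V$ when elements are counted by the size of their tree diagrams. They noted that counting by word length was not feasible.

\begin{thm}\label{th:generic}
Let $G$ be $T$ or $V$, with any finite symmetric generating set, and let $k\ge1$. Choose $k$ elements of $B(n)$ independently and uniformly. With probability tending to $1$ exponentially fast in $n$, they are north--south and they freely generate a free group with a wandering open set.
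\end{thm}

\paragraph{Main results.}
Everything except the growth gap holds in the following generality.

\begin{df}[North--south group]
A \emph{north--south group} is a finitely generated subgroup $G\le V$ such that:
\begin{enumerate}[label=(NS\arabic*)]
\item Every orbit of $G$ is dense in $X$.
\item $G$ contains a north--south element.
\end{enumerate}
\end{df}

\begin{ex}
The groups $T$ and $V$ are north--south groups: the prefix replacements $0\mapsto00$, $10\mapsto01$, $11\mapsto1$ define a north--south element. So are the Higman--Thompson groups $T_{d,r}$ and $V_{d,r}$, once their $r$ roots and $d$ letters are encoded by complete binary prefix codes.
\end{ex}

Groups act on the right. Let $(x|y)$ be the length of the common prefix of $x,y\in X$. For $g\in V$ and $\xi=(x,y)$ with $x\ne y$, put
$$\psi(g,\xi)=(xg|yg)-(x|y).$$
This function extends continuously to the diagonal of $X^2$. It is positive when $g$ contracts the pair $\xi$. The next theorem is our substitute for a constricting element.

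\begin{thm}\label{th:contraction}
Let $G$ be a north--south group, with any finite symmetric generating set. There are $C\ge1$ and $\delta\in(0,1]$ such that, for every $\xi\in X^2$ and every $n\ge 0$,
$$\#\{g\in S(n):\psi(g,\xi)\le\delta n\}\le Ce^{(\omega(G)-\delta)n}.$$
\end{thm}

\begin{thm}\label{th:general}
Parts (i) and (iii) of Theorem~\ref{th:thompson}, and Theorem~\ref{th:generic}, hold for every north--south group and every finite symmetric generating set.
\end{thm}

\begin{rem}
\begin{enumerate}[label=(\roman*)]
\item The gap $\varepsilon$ cannot be chosen independently of $S$ \cite[Theorem~1.3]{SY}. For $V$, even $\omega(G)$ can be arbitrarily small \cite{SS}.
\item The group $F$ fixes two points of $X$, so it is not a north--south group. We prove nothing about its own word metrics.
\end{enumerate}
\end{rem}

Theorem~\ref{th:contraction} is a counting analogue of the contraction of random walks on groups of circle homeomorphisms \cite{Mal}. The difficulty is that the letters of a geodesic are not independent, and that we have no description of the geodesics. The starting observation is that along any word there are many times at which some piece of $X$ of definite size is moved rigidly by the whole past and the whole future. The subwords between two such times can be glued to each other and then recovered from the product.

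Several ideas are borrowed. Gluing after bounded corrections follows Yang's extension lemma \cite{Yang}. The resulting inequality is of Kraft--McMillan type \cite{McM}, as is the free product criterion of \cite{DPPS} used in \cite{Leg}. Gaining entropy by choosing where to cut or modify a word goes back to H.~Kesten's work on self-avoiding walks \cite{Kes}, and is also central in \cite{DY}.

\paragraph{Conjugacy growth.}
The groups $T$ and $V$ have exponential conjugacy growth \cite{EEL}. We determine its order of magnitude. The analogous estimate for acylindrically hyperbolic groups, in the form $\#B(n)/n$, is in \cite{DY}.

\begin{thm}\label{th:conjugacy}
Let $G$ be a north--south group, with any finite symmetric generating set. For $n\ge1$, the number of conjugacy classes that meet $B(n)$ lies between two positive constant multiples of $e^{\omega(G)n}/n$.
\end{thm}

A power series whose coefficients satisfy such bounds is not algebraic, by \cite[Theorem~D]{Fla}; see \cite{AC}. Hence the conjugacy growth series of $T$ and $V$ are transcendental for every finite symmetric generating set.

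\paragraph{Outline of the paper.}
Section~\ref{sec:cones} sets up the action on $X$, and Section~\ref{sec:criteria} contains two general counting criteria. In Section~\ref{sec:porous} we count the elements that can be glued, which we call porous. Section~\ref{sec:contraction} cuts geodesics into porous pieces and proves Theorem~\ref{th:contraction}. Section~\ref{sec:group} treats balls, generic elements and conjugacy classes. Section~\ref{sec:subgroups} treats subgroups and their cosets.

\section{Cone geometry}\label{sec:cones}

\paragraph{Cones.}
The \emph{cone} $[w]\subset X$ is the set of sequences that begin with the finite word $w$. Its \emph{depth} $\dep[w]$ is the length of $w$, and its \emph{children} are $[w0]$ and $[w1]$. Two cones are nested or disjoint. The \emph{similarity} from $[w]$ onto $[w']$ is the map $wx\mapsto w'x$.

\begin{df}
A cone is \emph{regular} for $g\in V$ if $g$ restricts on it to a similarity onto a cone. Otherwise it is \emph{singular}. The maximal regular cones are the \emph{leaves} of $g$. We write $N(g)$ for the number of singular cones.
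\end{df}

Subcones of regular cones are regular. The leaves of $g$ partition $X$, and $g$ maps them onto the leaves of $g^{-1}$. There are $N(g)+1$ leaves. All of them have depth at most $N(g)$, and one has depth at most $\log_2(N(g)+1)$. An element is determined by two binary trees and a bijection between their leaves, so
\begin{equation}\label{eq:few}
\#\{g\in V:N(g)\le N\}\le16^N(N+1)!.
\end{equation}

If $x$ and $y$ lie in a cone $I$ that is regular for $g$, then $\psi(g,(x,y))=\dep(Ig)-\dep(I)$. We abbreviate $\chi(g,x)=\psi(g,(x,x))$. If $x$ and $y$ lie in different leaves of $g$, then $xg$ and $yg$ lie in different leaves of $g^{-1}$. In both cases $|\psi(g,(x,y))|$ is at most the largest depth of a leaf of $g$ or $g^{-1}$. Thus, for all $\xi\in X^2$,
\begin{equation}\label{eq:cocycle}
|\psi(g,\xi)|\le N(g),\qquad\text{and}\qquad \psi(gh,\xi)=\psi(g,\xi)+\psi(h,\xi g).
\end{equation}

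\begin{conv}
From now on, $G$ is a north--south group, $S$ is a finite symmetric generating set, and $\omega=\omega(G)$. The integer $D\ge1$ bounds the depth of the leaves of all the elements of $S$. In particular $|\psi(g,\xi)|\le D|g|$. The letter $C$ denotes constants that depend only on $(G,S)$ and may change from line to line.
\end{conv}

\paragraph{Words.}
Order $S$, and represent each $g\in S(n)$ by its lexicographically first geodesic word $s_1\cdots s_n$. Each subword is then the chosen word of the element it represents. A \emph{time} of $g$ is an integer between $0$ and $n$. For times $i$ and $j$, in either order, put
$$g_i=s_1\cdots s_i,\qquad g_{i,j}=g_i^{-1}g_j.$$

\begin{lem}\label{lem:transport}
Let $i,j$ be times of $g$, let $I$ be a cone, and let $\xi\in I^2$. Assume that $\dep(I)+\psi(g_{i,l},\xi)\ge D$ for every time $l\ne j$ between $i$ and $j$. Then $I$ is regular for $g_{i,j}$. In particular, every cone of depth at least $D|g|$ is regular for $g$.
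\end{lem}

\begin{proof}
Move $l$ from $i$ to $j$. If $I$ is regular for $g_{i,l}$, then $Ig_{i,l}$ is a cone of depth $\dep(I)+\psi(g_{i,l},\xi)\ge D$. So it is regular for the next generator.
\end{proof}

\paragraph{A north--south element.}
Let $a\in G$ be north--south. Then $a$ fixes $a^+$ and $a^-$, and $a^{-1}$ is north--south with the two points exchanged. Choose disjoint cones $P\ni a^+$ and $Q\ni a^-$ of depth at least $2$, with $P$ regular for $a$ and $Q$ regular for $a^{-1}$. The cones $P$ and $Pa$ are nested, and the convergence of $a^k$ forces $Pa\subsetneq P$. Likewise $Qa^{-1}\subsetneq Q$. After replacing $a$ by a power, we also have
$$(X-Q)a\subset P,\qquad\text{or equivalently}\qquad (X-P)a^{-1}\subset Q.$$
We keep $a$, $P$ and $Q$ fixed.

\begin{lem}\label{lem:reach}
For every cone $I$ there are $u,v\in G$, of length at most $C(\dep(I)+1)$, such that $P$ is regular for $u$, $Q$ is regular for $v$, and $Pu\cup Qv\subset I$.
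\end{lem}

\begin{proof}
First we show that for every $x\in X$ there is $f\in G$ with $\chi(f,x)<0$. Suppose not. By Lemma~\ref{lem:transport}, the cone $J$ of depth $D$ containing $x$ is regular for every $f\in G$. Hence $\chi(f,\cdot)\ge0$ on $J$ for every $f$. By (NS1) there is $h\in G$ with $a^-h\in J$. But $\chi(h^{-1}a^k,a^-h)\to-\infty$, a contradiction.

By compactness there are $R_0$ and a finite subset of $G$ such that every cone of depth at least $R_0$ is mapped by some element of this subset, by a similarity, onto a cone of smaller depth. By induction on the depth, it is enough to treat the finitely many cones $I$ of depth less than $R_0$. Choose $h\in G$ with $a^+h\in I$, and take $u=a^kh$ with $k$ large. The element $v$ is obtained in the same way from $a^{-1}$.
\end{proof}

Applied to the two children of $P$, the lemma gives two elements that generate a free semigroup. Hence $\omega>0$.

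\section{Growth estimation criteria}\label{sec:criteria}

The \emph{weight} of a subset $A\subset G$ is the value of its Poincar\'e series at $\omega$:
$$W(A)=\sum_{g\in A}W(g),\qquad W(g)=e^{-\omega|g|}.$$
We have $W(gh)\ge W(g)W(h)$, with equality when the lengths add. The sequence $W(S(n))$ is submultiplicative and has exponential rate zero. By Fekete's lemma, $W(S(n))\ge1$.

\begin{prop}\label{prop:kraft}
Let $\M\subset G$ be a subsemigroup, let $A\subset\M$, and let $\mu\ge 1$. Assume that every $w\in\M$ has at most $\mu$ factorisations $w=gh$ with $g\in A$ and $h\in\M$. Then $W(A)\le\mu$.
\end{prop}

\begin{proof}
We may assume that $\varnothing\ne A\subset B(n)$. Fix $h\in\M$. Given the product $g_1\cdots g_kh$ with $g_i\in A$, there are at most $\mu$ possibilities for $g_1$, then at most $\mu$ for $g_2$, and so on. Hence $W(A)^k\le\mu^kW(B(kn))$. Take $k$-th roots and let $k\to\infty$.
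\end{proof}

\begin{prop}\label{prop:linear}
If $W(B(n))\le\mu(n+1)$, then $W(S(n))\le\mu^2$.
\end{prop}

\begin{proof}
For $0\le i\le n$, submultiplicativity gives $2W(S(n))^{1/2}\le W(S(i))+W(S(n-i))$. Sum over $i$.
\end{proof}

\section{Porous elements}\label{sec:porous}

\begin{df}
An element $g$ is \emph{$R$-porous} if each of $g$ and $g^{-1}$ has a regular cone of depth at most $R$.
\end{df}

\begin{df}
Let $\xi=(x,y)\in X^2$. A \emph{witness} for $(g,\xi)$ is a cone that contains $xg$ and that either is regular for $g^{-1}$ or does not contain $yg$. We write $r(g,\xi)$ for the least depth of a witness.
\end{df}

A subcone of a witness is a witness as long as it contains $xg$. By Lemma~\ref{lem:transport}, $r(g,\xi)\le D|g|$. The goal of the section is the following bound, which does not involve word length.

\begin{prop}\label{prop:porous}
There is $C_0\ge1$ such that, for all integers $R,t\ge0$ and all $\xi\in X^2$,
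$$W\{g\in G:\ g\text{ is $R$-porous and }r(g,\xi)\le t\}\le C_0^{R+1}(t+1).$$
\end{prop}

Let $\M$ be the set of $h\in G$ such that:
\begin{enumerate}[label=(M\arabic*)]
\item $Q$ is regular for $h^{-1}$.
\item On $X-Q$ we have $h=a\sigma_h$, where $\sigma_h$ is a similarity from $P$ onto a subcone of $P$.
\end{enumerate}
The similarity $\sigma_h$ is unique, since it is prescribed on a non-empty open set. Put
$$e(h)=\dep(P\sigma_h)-\dep(P).$$
Note that $a\in\M$. For $h\in\M$ we have $(X-Q)h\subset P$, so $Qh^{-1}\subset Q$. It follows that $\M$ is a semigroup, with $\sigma_{gh}=\sigma_g\,a\,\sigma_h$. The set $Qh$ is a proper subset of $X$ that contains $X-P$. Since $\dep(P)\ge2$, it is not a cone. Thus $Q$ is singular for every $h\in\M$.

\begin{lem}\label{lem:decode}
Let $w=gh$ with $g,h\in\M$.
\begin{enumerate}[label=(\roman*)]
\item The pair $(g,h)$ is determined by $w$ and the integer $e(h)$.
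\item If $\xi=(x,y)$ and $xg,yg\notin Q$, then $e(h)\le r(w,\xi)\le e(h)+r(g,\xi)+C$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $K=Qg^{-1}$. It is a cone, and $g$ restricts to the similarity from $K$ onto $Q$. Hence $K$ is singular for $w$.

(i) The cone $P\sigma_h$ contains $P\sigma_w$, so it is determined by its depth. Therefore we know $h$ on $X-Q$. We then know $K$, because $(X-K)w=(X-Q)h$. This gives $g$ on $K$. On $X-K$, the element $g$ is $w$ followed by the inverse of $h|_{X-Q}$.

(ii) Let $J$ be a witness for $(w,\xi)$. Both $xw$ and $yw$ lie in $P\sigma_h$. If $yw\notin J$, then $J\subset P\sigma_h$. Otherwise $Jw^{-1}$ is a cone that is regular for $w$. It does not contain the singular cone $K$, and it is not contained in $K$ since $x\notin K$. So it is disjoint from $K$, and again $J\subset(X-Q)h\subset P\sigma_h$. This proves the first inequality.

Now let $J$ be the witness for $(g,\xi)$ of depth $r(g,\xi)+\dep(Q)+D|a|$. It is disjoint from $Q$ and regular for $a$, hence regular for $h$. So $Jh$ is a witness for $(w,\xi)$, of depth at most $\dep(J)+D|a|+e(h)$.
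\end{proof}

\begin{lem}\label{lem:normalise}
For each integer $R\ge0$ there is a set of at most $4^{R+4}$ pairs $(f,f')\in G^2$, with $|f|,|f'|\le C(R+1)$, having the following property. For every $R$-porous element $g$ and all $x,y\in X$, one of the pairs satisfies
$$fgf'\in\M\qquad\text{and}\qquad xgf',\,ygf'\notin Q.$$
\end{lem}

\begin{proof}
Let $I_0$ and $J_0$ be cones of depth at most $R$, regular for $g$ and $g^{-1}$ respectively. One of the four grandchildren of $J_0$ contains neither $xg$ nor $yg$. Since cones are nested or disjoint, we can choose a child $J$ of this grandchild and a child $I$ of $I_0$ with $Ig\cap J=\varnothing$. Lemma~\ref{lem:reach} gives $u$ and $v$, depending only on $I$ and $J$, which are similarities on $P$ and $Q$ respectively, with $Pu\subset I$ and $Qv\subset J$. Put
$$k=D(|u|+|v|+|a|)+1,\qquad f=a^ku,\qquad f'=v^{-1}a^k.$$
There are at most $4^{R+4}$ choices for $(I,J)$, and the lengths are as required.

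The element $a^{k-1}ug$ maps $P$ by a similarity onto a cone of depth at least $k-1$ that is disjoint from $Qv$. This cone is regular for $v^{-1}a$, which sends it into $(X-Q)a\subset P$. There $a^{k-1}$ is a similarity into $P$. This proves (M2) for $fgf'$.

In the same way, $a^{-k}vg^{-1}$ maps $Q$ by a similarity onto a cone of depth at least $k$ that is disjoint from $Pu$. This cone is regular for $u^{-1}a^{-1}$, which sends it into $Q$. This proves (M1).

Finally, $xg$ and $yg$ are not in $Qv$, so $f'$ sends them into $P$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:porous}]
For $\xi=(x,y)$, let
$$A(\xi,t)=\{g\in\M:\ xg,yg\notin Q,\ r(g,\xi)\le t\}.$$
If $w=gh$ with $g\in A(\xi,t)$ and $h\in\M$, then $r(w,\xi)-t-C\le e(h)\le r(w,\xi)$ by Lemma~\ref{lem:decode}~(ii). So Lemma~\ref{lem:decode}~(i) and Proposition~\ref{prop:kraft} give
\begin{equation}\label{eq:A}
W(A(\xi,t))\le t+C.
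\end{equation}

Next, for all $f,g,f'\in G$,
$$r(fgf',\xi f^{-1})\le r(g,\xi)+D|f|+2D|f'|.$$
Indeed, let $J$ be the witness for $(g,\xi)$ of depth $r(g,\xi)+D|f|+D|f'|$. It is regular for $f'$. If it contains $yg$, then the largest witness is regular for $g^{-1}$. In that case $Jg^{-1}$ has depth at least $D|f|$ and is regular for $f^{-1}$. In either case $Jf'$ is a witness for $(fgf',\xi f^{-1})$.

By Lemma~\ref{lem:normalise}, the set in the statement is therefore covered by at most $4^{R+4}$ sets of the form $f^{-1}A(\xi f^{-1},t+C(R+1))f'^{-1}$. Multiplying by $f^{-1}$ and $f'^{-1}$ changes weights by a factor at most $e^{C(R+1)}$. Now apply \eqref{eq:A}.
\end{proof}

\section{Forcing contraction}\label{sec:contraction}

This section proves Theorem~\ref{th:contraction}. We show that along a typical geodesic the function $i\mapsto\psi(g_i,\xi)$ has large rises inside every long interval. Then we show that such a function cannot have large falls.

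\subsection{Finding holes}

\begin{df}
A time $i$ of $g$ is a \emph{hole} if some cone of depth at most $D$ is regular for $g_{i,j}$ for every time $j$. We write $m(g)$ for the number of holes.
\end{df}

If $i$ and $j$ are holes, then $g_{i,j}$ is $D$-porous.

\begin{lem}\label{lem:holes}
For every $g\in G$ we have $N(g)+1\le2^{D+1}m(g)$.
\end{lem}

\begin{proof}
We may assume $g\neq1$. Consider the maximal cones that are regular for all the prefixes $g_j$. They form a partition of $X$ that refines the leaves of $g$, so there are at least $N(g)+1$ of them. Let $I$ be one of them and let $I'$ be its parent. Let $i$ be the least time such that $I'$ is singular for $g_{i+1}$. Then $I'g_i$ is a cone that is singular for a generator, so its depth is less than $D$. Hence $Ig_i$ has depth at most $D$. It is regular for every $g_{i,j}$, so $i$ is a hole. The cone $I$ is determined by $i$ and $Ig_i$, and there are fewer than $2^{D+1}$ cones of depth at most $D$.
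\end{proof}

\begin{cor}\label{cor:poly}
For every $n\ge0$ we have $W(B(n))\le(n+2)^C$.
\end{cor}

\begin{proof}
Let $g\in B(n)$. By Lemma~\ref{lem:holes}, $g$ is $R$-porous for $R=D+1+\lceil\log_2(n+1)\rceil$. Also $r(g,\xi)\le Dn$. Apply Proposition~\ref{prop:porous}.
\end{proof}

\subsection{Rises}

For $g\in S(n)$ and $\xi\in X^2$, put $d(i)=\psi(g_i,\xi)$. For $k\ge1$, define
$$U_k(g,\xi)=\max\sum_{l=1}^k\bigl(d(j_l)-d(i_l)\bigr),$$
where the maximum is over $0\le i_1\le j_1\le\dots\le i_k\le j_k\le n$.

\begin{lem}\label{lem:rise}
There is $c\in(0,1/2)$ such that, for all $n$, $k$ and $\xi$,
$$W\{g\in S(n):\ c\,m(g)\ge Dk,\ \ U_k(g,\xi)\le c\,m(g)\}\le(n+2)^Ce^{-k}.$$
\end{lem}

\begin{proof}
Let $C_1=C_0^{D+1}$ and $c=(8e^3C_1)^{-1}$. By Proposition~\ref{prop:porous} and summation by parts, for all $\lambda\ge1$ and $\zeta\in X^2$,
\begin{equation}\label{eq:laplace}
\sum_{h\ D\text{-porous}}W(h)\,e^{-r(h,\zeta)/\lambda}\le C_1\sum_{t\ge0}e^{-t/\lambda}\le2C_1\lambda.
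\end{equation}
Fix $m\le n+1$ with $cm\ge Dk$, and let $A$ be the part of our set on which $m(g)=m$. Put $\lambda=cm/k\ge D$ and $K=\lfloor m/(k+1)\rfloor$. Then $K\ge1$ and $K\ge m/(4k)$.

Let $g\in A$. Split its first $(k+1)K$ holes into $k+1$ consecutive groups of size $K$. Choose one hole in each group, say $i_0<\dots<i_k$. This gives $K^{k+1}$ different factorisations
$$g=u\,h_1\cdots h_k\,v,\qquad u=g_{i_0},\quad h_l=g_{i_{l-1},i_l},$$
in which the lengths add and every $h_l$ is $D$-porous. Put $\xi_l=\xi uh_1\cdots h_{l-1}$ and
$$t_l=\max\{d(i_l)-d(i):\ i_{l-1}\le i\le i_l\}.$$
Consider the cone of depth $D+t_l$ containing the first point of $\xi g_{i_l}$. If it also contains the second point, then it is regular for $h_l^{-1}$, by Lemma~\ref{lem:transport}. So it is a witness, and $r(h_l,\xi_l)\le D+t_l$. Consequently
$$\sum_{l=1}^kr(h_l,\xi_l)\le Dk+U_k(g,\xi)\le2k\lambda.$$

Now sum the weights of all these factorisations, over all $g\in A$. Apply \eqref{eq:laplace} to $h_k,\dots,h_1$ in turn, noting that $\xi_l$ depends only on the factors before $h_l$. We obtain
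$$K^{k+1}W(A)\le W(B(n))^2\,e^{2k}(2C_1\lambda)^k.$$
Since $\lambda\le4cK$, this gives $W(A)\le W(B(n))^2e^{-k}$. Sum over $m$ and use Corollary~\ref{cor:poly}.
\end{proof}

\subsection{Falls}

The number of holes is not yet known to be proportional to the length. Because of the factorial in \eqref{eq:few}, we only have this up to a logarithm. The next argument tolerates that loss.

\begin{prop}\label{prop:window}
There is $c'>0$ such that, for every large enough integer $L$ and every $\xi\in X^2$,
$$W\{g\in S(L):\ \psi(g,\xi)<c'L/\log L\}\le L^Ce^{-(\log L)^4}.$$
\end{prop}

\begin{proof}
Put $k=\lceil(\log L)^4\rceil$ and $c_1=2^{-D-1}c$. Call a pair $(h,\zeta)\in G\times X^2$ \emph{typical} if
$$N(h)\ge\frac{\omega|h|}{2\log L}\qquad\text{and}\qquad U_k(h,\zeta)\ge c_1N(h).$$
Let $\sqrt L\le n\le L$. By \eqref{eq:few}, at most $e^{2\omega n/3}$ elements of $S(n)$ violate the first condition. Their weight is at most $e^{-\omega n/3}\le e^{-k}$. The other elements satisfy $c\,m(h)\ge c_1N(h)\ge Dk$, by Lemma~\ref{lem:holes}. So, by Lemma~\ref{lem:rise}, for each $\zeta$ the set of $h\in S(n)$ such that $(h,\zeta)$ is not typical has weight at most $L^Ce^{-k}$.

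Sum this bound over the position of a subword, and over the prefix and the suffix surrounding it, using Corollary~\ref{cor:poly}. Outside a subset of $S(L)$ of weight at most $L^Ce^{-k}$, the pair $(g_{i,j},\xi g_i)$ is typical whenever $j-i\ge\sqrt L$. Fix such an element $g$.

The \emph{fall} of an interval of times $[i,j]$ is $\max\{d(i)-d(j),0\}$. Define $\beta\in(1,2]$ by $(k+1)^{\beta-1}=1+c_1$.

\begin{cla}
Every fall is at most $DL^{1-(\beta-1)/4}$.
\end{cla}

Let $\rho$ be the largest value of $\varphi^\beta/\ell$, where $\varphi$ is the fall of an interval of length $\ell\ge1$. We may assume $\rho>0$. Take an interval that attains $\rho$, and suppose that $\ell\ge\sqrt L$. By typicality and \eqref{eq:cocycle}, it contains $k$ non-overlapping subintervals along which $d$ increases by at least $c_1\varphi$ in total. So the falls $\varphi_0,\dots,\varphi_k$ of the complementary intervals add up to at least $(1+c_1)\varphi$. By convexity,
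$$\rho\ell\ge\sum_{l=0}^k\varphi_l^\beta\ge(k+1)^{1-\beta}(1+c_1)^\beta\varphi^\beta>\varphi^\beta=\rho\ell.$$
This is absurd, so $\ell<\sqrt L$. Since $\varphi\le D\ell$, we get $\rho\le D^\beta L^{(\beta-1)/2}$. Every fall is thus at most $(\rho L)^{1/\beta}\le DL^{1-(\beta-1)/(2\beta)}$, and the claim follows.

The number $\beta-1$ is at least a positive constant times $1/\log\log L$. So, by the claim, any $k+1$ falls add up to $o(L/\log L)$. On the other hand, $U_k(g,\xi)\ge c_1\omega L/(2\log L)$. The value $d(L)=\psi(g,\xi)$ is at least $U_k(g,\xi)$ minus the sum of $k+1$ falls. Hence $c'=c_1\omega/4$ works.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:contraction}]
Let $L$ be large and put $\theta=(\log L)^3/L$. By \eqref{eq:cocycle}, the sequence
$$Z(n)=\sup_{\xi\in X^2}\ \sum_{g\in S(n)}W(g)\,e^{-\theta\psi(g,\xi)}$$
is submultiplicative. Proposition~\ref{prop:window}, Corollary~\ref{cor:poly} and the bound $\psi\ge-DL$ on $S(L)$ give
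$$Z(L)\le L^Ce^{-c'(\log L)^2}+L^Ce^{D(\log L)^3-(\log L)^4}.$$
Fix $L$ such that $Z(L)<1$. Then $Z(n)\le Ce^{-\eta n}$ for some $\eta>0$. With $\delta=\min\{1,\eta/(1+\theta)\}$, we obtain
\begin{equation}\label{eq:main}
W\{g\in S(n):\psi(g,\xi)\le\delta n\}\le e^{\theta\delta n}Z(n)\le Ce^{-\delta n}
\end{equation}
for all $n$ and $\xi$. This is the statement of the theorem.
\end{proof}

\section{Growth of north--south groups}\label{sec:group}

\subsection{Balls}

\begin{thm}[Theorems~\ref{th:thompson}~(i) and~\ref{th:general}]\label{th:pure}
For every $n\ge0$ we have $1\le W(S(n))\le C$. In particular, $e^{\omega n}\le\#B(n)\le Ce^{\omega n}$. Moreover, $\#(\M\cap B(n))\ge e^{\omega n}/C$ for all large $n$.
\end{thm}

\begin{proof}
Fix $x\in X$ and let $E=\{u\in G:\chi(u,x)\le0\}$. By \eqref{eq:main}, $W(E)<\infty$.

Let $g\in S(n)$. Let $i$ be the last time with $g_i\in E$, and let $j\ge i$ be the first time with $g_{n,j}\in E$. For $i\le l\le j$ we have $\chi(g_{i,l},xg_i)\ge0$ and $\chi(g_{j,l},xg_{n,j})\ge0$. By Lemma~\ref{lem:transport}, the element $h=g_{i,j}$ is $D$-porous. Thus
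\begin{equation}\label{eq:core}
g=uhv^{-1},\qquad u,v\in E,\qquad |g|=|u|+|h|+|v|.
\end{equation}
By Proposition~\ref{prop:porous}, $W(B(n))\le W(E)^2C_0^{D+1}(Dn+1)$. So $W(S(n))\le C$ by Proposition~\ref{prop:linear}. The bounds on $\#B(n)$ follow because $\omega>0$.

The elements of $S(n)$ for which $|u|>b$ or $|v|>b$ in \eqref{eq:core} have weight at most $C\,W(E)\,W(E-B(b))$. Fix $b$ so that this is at most $1/2$. Then $B(n)$ contains at least $e^{\omega n}/(2\,\#B(b)^2)$ elements that are $D$-porous. Lemma~\ref{lem:normalise} sends them into $\M\cap B(n+C)$ by a map with bounded fibres.
\end{proof}

\subsection{Generic elements}

\begin{lem}\label{lem:spread}
Let $x\in X$, and let $I$ be a cone of depth $\ell\le t$. Then
$$W\{g\in S(t):xg\in I\}\le Ce^{-\delta\ell/D}.$$
\end{lem}

\begin{proof}
Fix $y\in I$. Cut the word of $g$ as $g=uv$, with $|v|=\lfloor\ell/D\rfloor$. The cone $I$ is regular for $v^{-1}$. So if $xg\in I$, then $\chi(v^{-1},y)=-\chi(v,xu)$. Hence $\chi(v^{-1},y)\le0$ or $\chi(v,xu)\le0$. For each $u$, apply \eqref{eq:main} to $v^{-1}$ and to $v$. Then sum over $u$, using Theorem~\ref{th:pure}.
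\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:generic}, for any north--south group]
Let $n$ be large, and put
$$m=\lfloor\delta n/8\rfloor,\qquad t=\lfloor m/D\rfloor,\qquad \ell=\lfloor\delta t\rfloor.$$
The proportion of $B(n)$ occupied by a subset is at most its weight. So we may discard sets of exponentially small weight. By Theorem~\ref{th:pure}, we may also assume $|g|\ge n/2$.

Fix $o\in X$. Let $Q_g$ be the cone of depth $\ell$ containing $og_t^{-1}$, and let $P_g$ be the cone of depth $\ell$ containing $og_{|g|-t,|g|}$. They depend only on the first and on the last $t$ letters of $g$, respectively.

\begin{cla}
Outside a set of exponentially small weight, every cone of depth $m$ that is disjoint from $Q_g$ is regular for $g$, and $(X-Q_g)g$ lies in a cone $P_g'$ of depth $m$.
\end{cla}

Let $Y$ contain one point from each cone of depth $D$. Let $I$ be a cone of depth $m$ that is singular for $g$, and let $i$ be least such that $I$ is singular for $g_{i+1}$. Then $i\ge t$, and $Ig_i$ is a cone of depth less than $D$. So $I$ contains $(yg_{i,t})g_t^{-1}$ for some $y\in Y$. The points $yg_{i,t}$, for $y\in Y$ and $i\ge t$, depend only on the suffix $g_{t,|g|}$. There are at most $2^D(n+1)$ of them. For each suffix, apply \eqref{eq:main} to $g_t^{-1}$ and to the pairs $(o,yg_{i,t})$. Outside a set of weight at most $Cn^2e^{-\delta t}$, the element $g_t^{-1}$ sends all these points into $Q_g$. Then $I\subset Q_g$.

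Now let $Y'$ contain one point from each cone of depth $m$. Apply \eqref{eq:main} to $g$ and to the pairs $(o,y)$ and $(y,y)$, for $y\in Y'$. Outside a set of weight at most $C2^me^{-\delta n/2}$, we have $(og|yg)\ge m$ and $\chi(g,y)>0$ for all $y\in Y'$. So every regular cone of depth $m$ is sent into the cone of depth $m$ that contains $og$. This gives the claim.

Read the word backwards. We may likewise assume that every cone of depth $m$ disjoint from $P_g$ is regular for $g^{-1}$, and that $(X-P_g)g^{-1}$ lies in a cone $Q_g'$ of depth $m$. A point outside $Q_g\cup Q_g'$ is sent by $g$ into $P_g'\cap P_g$. Hence $P_g'\subset P_g$, and similarly $Q_g'\subset Q_g$.

By Lemma~\ref{lem:spread}, applied to the last $t$ letters with the other letters fixed, we may assume $P_g\ne Q_g$. Then $g$ maps $P'_g$ by a similarity onto a proper subcone of itself, and $g^{-1}$ does the same for $Q'_g$. Let $g^+$ and $g^-$ be the fixed points of these two similarities. Since $Q_gg^{-1}\subset Q_g'$, the sets $Q_gg^{-j}$ decrease to $\{g^-\}$. So a compact set that avoids $g^-$ is sent by some power of $g$ into $X-Q_g$, and then into $P'_g$. Thus $g$ is north--south.

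Finally, take $k$ independent elements. By Lemma~\ref{lem:spread} and Theorem~\ref{th:pure}, their $2k$ cones $P_g,Q_g$ are pairwise distinct, except with exponentially small probability. Let $U$ be another cone of depth $\ell$. Since $(X-Q_g)g\subset P_g$ and $(X-P_g)g^{-1}\subset Q_g$, every non-trivial reduced word in the $k$ elements sends $U$ into the union of the $2k$ cones. So the elements freely generate a free group, for which $U$ is wandering.
\end{proof}

\subsection{Conjugacy classes}

Every $h\in\M$ is north--south, with $h^+\in P$ and $h^-\in Q$. Indeed, $h|_P$ and $h^{-1}|_Q$ are similarities onto proper subcones, and $(X-Q)h\subset P$.

\begin{lem}\label{lem:conjugates}
An element $h\in\M$ has at most $D|h|$ conjugates in $\M$.
\end{lem}

\begin{proof}
Let $g=fhf^{-1}\in\M$, with $f\in G$. Then $g^\pm f=h^\pm$. For large $k$, the cone $P\sigma_{g^k}$ is a small neighbourhood of $g^+$, so $f$ maps it by a similarity into $P$. In the same way, $f^{-1}$ maps $Qh^{-k}$ by a similarity into $Q$. Hence $fh^{2k}=g^kfh^k$ belongs to $\M$. Replacing $f$ by this element, we may assume $f\in\M$. By the same argument, $h^jf^{-1}\in\M$ for all large even $j$.

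Thus $h^j=(h^jf^{-1})f$ is a factorisation in $\M$. By Lemma~\ref{lem:decode}~(i), a conjugator $f$ of this kind is determined by $e(f)$. Replacing $f$ by $fh$ does not change $g$, and adds $\chi(h,h^+)$ to $e(f)$. So $g$ is determined by $e(f)$ modulo $\chi(h,h^+)$, and $1\le\chi(h,h^+)\le D|h|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:conjugacy}]
The lower bound follows from Lemma~\ref{lem:conjugates} and Theorem~\ref{th:pure}.

For the upper bound, it suffices to show that at most $Ce^{\omega n}/n$ classes have minimal length exactly $n$. The classes that are not north--south are exponentially negligible, by the previous subsection. In each remaining class, take a word of length $n$. Its $n$ cyclic permutations represent elements of $S(n)$. These elements are pairwise distinct for at most $\#S(n)/n$ classes.

In any other class, some $g\in S(n)$ satisfies $g=uv=vu$ with $0<|u|\le n/2$. The centraliser of a north--south element $g$ fixes $g^\pm$. The homomorphism $\chi(\cdot,g^+)$ is injective on it: an element of the kernel is the identity near $g^+$ and commutes with $g$, so it is trivial. Therefore some non-zero power of $u$ equals a positive power of $g$.

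It follows that $u$ has exactly two fixed points, one of which is $g^+$, and that $\chi(\cdot,g^+)$ is injective on the centraliser of $u$. Since $1\le\chi(g,g^+)\le Dn$, each $u$ leaves at most $2Dn$ possibilities for $g$. So there are at most $Cne^{\omega n/2}$ such classes.
\end{proof}

\section{Growth of subgroups}\label{sec:subgroups}

\subsection{Case \texorpdfstring{$\omega(H)\le\omega(G)-\varepsilon$}{of the growth gap}}

\begin{conv}
In this subsection, either $G=T$ and $\Lambda=F$, or $G=\Lambda=V$. For $\tau\in\Lambda$ and a cone $U=[w]$, the element $\tau_U\in G$ maps $wx$ to $w(x\tau)$ and is the identity outside $U$. We put $\Lambda_U=\{\tau_U:\tau\in\Lambda\}$ and $U^*=[w01]$.
\end{conv}

If $U\ne X$, then $\Lambda_U$ consists of all the elements of $G$ supported in $U$. If $U$ is regular for $g$, then $g^{-1}\tau_Ug=\tau_{Ug}$. For $H\le G$, let
$$\mathcal Z(H)=\{x\in X:\ \Lambda_U\not\subset H\text{ for every cone }U\ni x\}.$$
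Then $\mathcal Z(g^{-1}Hg)=\mathcal Z(H)g$. Theorem~\ref{th:thompson}~(ii) is the conjunction of the next two propositions.

\begin{prop}\label{prop:empty}
There is $\varepsilon>0$ such that $\omega(H)\le\omega-\varepsilon$ for every proper subgroup $H$ with $\mathcal Z(H)=\varnothing$.
\end{prop}

\begin{prop}\label{prop:nonempty}
There is $\varepsilon>0$ such that $\omega(H)\le\omega-\varepsilon$ for every subgroup $H$ with $\mathcal Z(H)\ne\varnothing$.
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:empty}]
By compactness, there is $m\ge1$ such that $\Lambda_U\subset H$ for every cone $U$ of depth $m$. Let $Y$ be the finite set formed by the least and the greatest points of these cones.

\begin{cla}
Every north--south element $g\in H$ satisfies $g^-\in Y$.
\end{cla}

Suppose that $g^-\notin Y$. Let $U^\pm$ be the cone of depth $m$ containing $g^\pm$. The $\Lambda_{U^-}$-orbit of $g^-$ is dense in $U^-$. The sets $U^-g^k$ cover $X-\{g^+\}$, so the $H$-orbit of $g^-$ is dense in $X$.

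Let $f\in G$ be the identity on some non-empty open set. Some $H$-conjugate $f'$ of $f$ is the identity near $g^-$. For large $k$, the element $g^{-k}f'g^k$ is supported in $U^+$, so it lies in $H$. Hence $f\in H$. Such elements $f$ generate a non-trivial normal subgroup of the simple group $G$. So $H=G$, a contradiction, and the claim holds.

Consequently, each $g\in H$ either is not north--south, or satisfies $\chi(g,y)<0$ for some $y\in Y$. The elements of $G$ of the first kind have growth rate less than $\omega$, by Theorem~\ref{th:generic}. Those of the second kind have growth rate at most $\omega-\delta$, by \eqref{eq:main}. Neither bound depends on $H$.
\end{proof}

For Proposition~\ref{prop:nonempty}, we insert elements $\tau_U$ into geodesics that represent elements of $H$. The places of insertion are dictated by $H$, so we need contraction at points chosen while the word is being read.

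\begin{df}
Let $t\ge1$. A \emph{$t$-marking} assigns to each $u\in G$ a set $M(u)\subset X$ of at most $t^2$ points. A time $i$ of $g\in S(n)$ is:
\begin{enumerate}[label=(\roman*)]
\item \emph{forward slow} if $\chi(g_{i,j},x)\le0$ for some $x\in M(g_i)$ and some time $j\ge i+t$;
\item \emph{backward slow} if $\chi(g_{i,j},x)\le0$ for some $x\in M(g_{i,n})$ and some time $j\le i-t$.
\end{enumerate}
\end{df}

\begin{lem}\label{lem:slow}
There is an integer $t_1\ge1$ with the following property. For every $t\ge t_1$ and every $t$-marking, the set of $g\in S(n)$ with at least $n/10$ forward slow times has weight at most $Ce^{-\delta n/20}$. The same holds for backward slow times.
\end{lem}

\begin{proof}
Take the first forward slow time $i_1$ and a corresponding time $j_1$. Then take the first forward slow time $i_2\ge j_1$, and continue. We obtain at most $n/t$ disjoint intervals $[i_l,j_l)$ that cover all the forward slow times. Their total length is at least $n/10$. There are at most $(et)^{2n/t}$ possible families of intervals.

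Fix one family, and sum over the corresponding factors of $g$. Given everything before it, a factor $g_{i_l,j_l}$ contributes at most $Ct^2e^{-\delta(j_l-i_l)}$, by \eqref{eq:main}. Each of the other factors contributes at most $C$, by Theorem~\ref{th:pure}. The total weight is therefore at most $C(Ct^4)^{n/t}e^{-\delta n/10}$. For $t$ large, this is the required bound. For backward slow times, read the word from the other end.
\end{proof}

The group $\Lambda_{[01]}\cong\Lambda$ is finitely generated and is contained in $[\Lambda,\Lambda]$. Indeed, $V$ is perfect, and $[F,F]$ consists of the elements of $F$ that are trivial near $0^\infty$ and $1^\infty$ \cite[Theorem~4.1]{CFP}. So we can fix a finite set $\Sigma\subset\Lambda-\{1\}$ such that the commutators $[\tau,\tau']$, for $\tau,\tau'\in\Sigma$, generate a group containing $\Lambda_{[01]}$.

\begin{df}
A pair $(U,\tau)$ is \emph{left blocked} for $H$ if no element of $H$ agrees with $\tau_U$ on $U$ and fixes every point to the left of $U$ in the lexicographic order. \emph{Right blocked} pairs are defined symmetrically.
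\end{df}

\begin{lem}\label{lem:blocked}
If $\Lambda_{U^*}\not\subset H$, then $(U,\tau)$ is left blocked or right blocked for some $\tau\in\Sigma$.
\end{lem}

\begin{proof}
Suppose not, and let $\tau,\tau'\in\Sigma$. Take $h\in H$ that agrees with $\tau_U$ on $U$ and is trivial to the left of $U$. Take $h'\in H$ that agrees with $\tau'_U$ on $U$ and is trivial to the right of $U$. Both elements preserve $U$ and each of its two sides. Hence $[h,h']=[\tau,\tau']_U$. These commutators generate a group containing $\Lambda_{U^*}$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:nonempty}]
Put $R=D(t_1+1)$. Choose an integer $t_2>t_1$ such that $2^R(Dt_2+1)\le t_2^2$, and put $R'=Dt_2$. Let $\mathcal C$ be the finite set of cones with depth between $R$ and $R'$. Let $b$ be the largest length of an element $\tau_I$ with $\tau\in\Sigma$ and $I\in\mathcal C$. None of these choices depends on $H$.

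Fix an order on $\mathcal C$. The \emph{mark} of a subgroup $H'\le G$ is the first cone $I\in\mathcal C$ with $\Lambda_{I^*}\not\subset H'$, if there is one. Let $M(H')$ consist of the least point of the mark, or be empty if there is no mark.

Fix $z\in\mathcal Z(H)$. For $g\in H\cap S(n)$ and a time $i$, put
$$H_i=g_i^{-1}Hg_i=g_{i,n}Hg_{i,n}^{-1}.$$
The two expressions agree because $g\in H$. So $H_i$ is determined by the prefix, and also by the suffix. We apply Lemma~\ref{lem:slow} four times:
\begin{enumerate}[label=(\alph*)]
\item forwards, to the $t_1$-marking $u\mapsto M(u^{-1}Hu)$;
\item backwards, to the $t_1$-marking $u\mapsto M(uHu^{-1})$;
\item forwards, to the $t_2$-marking $u\mapsto\{zu\}$;
\item backwards, to the constant $t_2$-marking $Y=\{w1^j0^\infty: w\in\{0,1\}^R,\ 0\le j\le R'\}$.
\end{enumerate}
Let $A$ be the set of $g\in H\cap S(n)$ that have fewer than $n/10$ slow times of each of the four kinds. The rest of $H\cap S(n)$ has weight at most $Ce^{-\delta n/20}$, so it remains to bound $W(A)$. Assume $n\ge10t_2$, and let $g\in A$. Call a time $i$ \emph{good} if $H_i$ has a mark $I_i$, and $i$ is slow for neither (a) nor (b).

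\begin{cla}
There are at least $n/2$ good times.
\end{cla}

Suppose that $i\ge t_2$ and that $H_i$ has no mark. Since $zg_i\in\mathcal Z(H_i)$, the point $zg_i$ lies in no cone $I^*$ with $I\in\mathcal C$. So its digits in positions $R+1,\dots,R'+2$ contain no factor $01$. Hence $(zg_i|y)\ge R'$ for some $y\in Y$. Cones of depth $R'$ are regular for $g_{i,i-t_2}$, so
$$\chi(g_{i,i-t_2},y)=\chi(g_{i,i-t_2},zg_i)=-\chi(g_{i-t_2,i},zg_{i-t_2}).$$
Thus $i$ is slow for (d), or $i-t_2$ is slow for (c). In total, at most $t_2+4n/10$ times fail to be good, which gives the claim.

Let $i$ be good, and let $x$ be the least point of $I_i$. We have $\chi(g_{i,j},x)>0$ when $|i-j|\ge t_1$, and $\chi(g_{i,j},x)\ge-Dt_1$ otherwise. By Lemma~\ref{lem:transport} and the choice of $R$, the cone $I_i$ is regular for every $g_{i,j}$. In particular, $U_i=I_ig_i^{-1}$ is a cone, it is regular for $g$, and $\Lambda_{U_i^*}\not\subset H$.

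If $i$ and $j$ are good and $|i-j|\ge t_1$, then $U_i$ and $U_j$ are disjoint. Indeed, for a common point $y$, the numbers $\chi(g_{i,j},yg_i)$ and $\chi(g_{j,i},yg_j)$ would both be positive, whereas their sum is zero.

Put $\rho=1/(4t_1\#\Sigma)$. By Lemma~\ref{lem:blocked} and the pigeonhole principle, there are $\tau\in\Sigma$, a side, and a set $\mathcal I(g)$ of at least $\rho n$ good times, all congruent modulo $t_1$, such that $(U_i,\tau)$ is blocked on that side for every $i\in\mathcal I(g)$. This splits $A$ into $2\#\Sigma$ classes. Let $A'$ be one of them, say the class of $\tau$ and the left side.

For $g\in A'$ and $J\subset\mathcal I(g)$, put
$$g^J=\Bigl(\prod_{i\in J}\tau_{U_i}\Bigr)g.$$
Since $\tau_{U_i}=g_i\tau_{I_i}g_i^{-1}$, this element is obtained by inserting $\tau_{I_i}$ into the word of $g$ at each time $i\in J$. Hence $|g^J|\le n+b\,\#J$.

\begin{cla}
The map $(g,J)\mapsto g^J$ is injective.
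\end{cla}

Suppose that $g^J=\tilde g^{\tilde J}=w$. Let $\mathcal U$ and $\tilde{\mathcal U}$ be the two corresponding families of cones. On each cone $U$ of either family, $w$ is $\tau_U$ followed by a similarity. So $U$ contains exactly $N(\tau)$ singular cones of $w$, and $U$ is one of them because $\tau\ne1$. Therefore no cone of $\mathcal U\cup\tilde{\mathcal U}$ strictly contains another, and distinct ones are disjoint. We have
$$\tilde gg^{-1}=\prod_{U\in\tilde{\mathcal U}}\tau_U^{-1}\prod_{U\in\mathcal U}\tau_U\ \in H.$$
If $\mathcal U\ne\tilde{\mathcal U}$, let $U$ be the leftmost cone that belongs to exactly one family. Then $\tilde gg^{-1}$ or its inverse agrees with $\tau_U$ on $U$ and is trivial to the left of $U$. This is impossible, since $(U,\tau)$ is left blocked. So $\mathcal U=\tilde{\mathcal U}$. It follows that $g=\tilde g$ and $J=\tilde J$, as claimed.

Summing over $g$ and $J$, and using Theorem~\ref{th:pure}, we obtain
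$$W(A')\,(1+e^{-\omega b})^{\rho n}\le W\bigl(B(n+b(n+1))\bigr)\le Cn.$$
The proposition follows, with $\varepsilon=\min\{\omega,\ \delta/20,\ \rho\log(1+e^{-\omega b})\}$.
\end{proof}

\subsection{Case \texorpdfstring{$\omega(G/H)=\omega(G)$}{of the quotient growth}}

Here $G$ is again any north--south group. The next statement completes the proofs of Theorems~\ref{th:thompson} and~\ref{th:general}.

\begin{prop}
If $H\le G$ has a wandering open set, then $\omega(G/H)=\omega(G)$.
\end{prop}

\begin{proof}
Let $U$ be wandering for $H$. By Lemma~\ref{lem:reach}, there is $u\in G$ with $Pu\subset U$. Then $Pgu\subset U$ for every $g\in\M$. If $guh=g'u$ with $g,g'\in\M$ and $h\in H$, then $Uh$ meets $U$. So $h=1$ and $g=g'$. The cosets $guH$, for $g\in\M$, are therefore pairwise distinct. By Theorem~\ref{th:pure}, at least $e^{\omega n}/C$ of them meet $B(n+|u|)$ when $n$ is large.
\end{proof}

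\end{document}
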